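\documentclass{amsart}
\usepackage{amssymb}
\title[Jumps and creases in the Blake--Zisserman problem]{Partial regularity of jumps and creases for the Blake--Zisserman functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\HH{\mathcal{H}}
\def\ex{\operatorname{ex}}
\def\rest{\,\llcorner\,}
\def\weak{\rightharpoonup}

\begin{document}
\begin{abstract}
Consider minimizers of the second order free discontinuity energy
$$\int_\Omega\big(|\nabla^2u|^2+\kappa|u-g|^2\big)+\alpha\,\HH^{n-1}(S_u)+\beta\,\HH^{n-1}(S_{\nabla u}\setminus S_u)$$
with bounded datum $g$. We show in every dimension that the discontinuity set is essentially closed. For $\beta\le\alpha<2\beta$ we show that, outside a closed set of $\HH^{n-1}$-measure zero, it is a hypersurface of class $C^{1,s}$ for all $s<1/2$.

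The first result extends a planar theorem of M. Carriero, A. Leaci and F. Tomarelli. The second appears to be new even in the plane. The main difficulty is that a crease cannot be moved independently of $u$. We overcome it by a scaling discrepancy argument, which resembles one introduced by J. Andersson and G.S. Weiss for the Bernoulli problem.
\end{abstract}
\maketitle

\section{Introduction}
The functional
\begin{equation}\label{bz}
E(u)=\int_\Omega\big(|\nabla^2u|^2+\kappa|u-g|^2\big)+\alpha\,\HH^{n-1}(S_u)+\beta\,\HH^{n-1}(S_{\nabla u}\setminus S_u)
\end{equation}
was proposed by A. Blake and A. Zisserman \cite{BZ} as the ``weak plate'' model for reconstructing an image or a surface from data $g$. The function $u$ may \emph{jump} along $S_u$ and may have a \emph{crease} along $S_{\nabla u}\setminus S_u$. Lower semicontinuity requires $0<\beta\le\alpha\le2\beta$, and we assume this throughout.

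We begin with what is known about \eqref{bz}. M. Carriero, A. Leaci and F. Tomarelli proved that a weak formulation has minimizers in every dimension \cite{CLT96}. In the plane they showed that the discontinuity set is essentially closed, which yields strong minimizers \cite{CLT97}. They also obtained density estimates \cite{CLT11}, and Euler equations along those parts of the discontinuity set that are assumed to be smooth \cite{CLT08}; see the survey \cite{CLT15}. To our knowledge two basic questions have remained open: closedness for $n\ge3$, and $C^1$-regularity of the discontinuity set for any $n\ge2$.

For first order energies the theory is much further developed. For the Mumford--Shah functional, closedness is due to E. De Giorgi, M. Carriero and A. Leaci \cite{DCL}. Regularity almost everywhere is due to G. David \cite{David} in the plane and to L. Ambrosio, N. Fusco and D. Pallara \cite{AFP97,AFP} in general. For the Griffith energy, closedness was proved in \cite{CCI}, and $\varepsilon$-regularity in \cite{LL} for separating cracks and in \cite{FLS} in the plane.

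In all of these problems the discontinuity set can be deformed freely. A crease cannot, because it is the set where the two branches of $u$ agree. Take $u=J|x_n|$, where $J$ is large; this is how a typical crease looks under magnification. Transporting $u$ by a diffeomorphism costs bending energy proportional to $J^2$. Moving the crease while keeping the branches fixed turns it into a jump, at an extra cost $\alpha-\beta$ per unit area however small the displacement.

Our results are the following. Let $n\ge2$, $\kappa\ge0$, $g\in L^\infty(\Omega)$, let $u$ be a local minimizer of \eqref{bz}, and let $K$ be the closure of $S_u\cup S_{\nabla u}$ in $\Omega$.
\begin{enumerate}
\item[(A)] \emph{$K$ is locally Ahlfors regular and differs from $S_u\cup S_{\nabla u}$ by an $\HH^{n-1}$-null set} (Theorem \ref{density}). Hence strong minimizers exist in every dimension (Corollary \ref{strong}).
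\item[(B)] \emph{If $\alpha<2\beta$, there is a relatively closed set $\Sigma\subset K$ with $\HH^{n-1}(\Sigma)=0$ such that $K\setminus\Sigma$ is a hypersurface of class $C^{1,s}$ for all $s<1/2$. If also $\alpha>\beta$, each component of $K\setminus\Sigma$ consists only of jump points or only of crease points} (Corollary \ref{regular}).
\end{enumerate}
Statement (B) follows from an $\varepsilon$-regularity result, Theorem \ref{main}. We do not prove (B) at the endpoint $\alpha=2\beta$, where two creases enclosing a steep ramp cost as much as one jump.

The idea behind (B) resembles an argument of J. Andersson and G.S. Weiss \cite[Proposition 7.1]{AW}. They compare the area of a flat free boundary with the area of its projection. The difference is of second order in the flatness, whereas the flux that it controls is of first order, and this discrepancy gives a homogeneous Neumann condition for the inhomogeneous blow-up limit. A crease has the same structure. Displacing it by $\zeta$ changes the mismatch of the two branches by $J\zeta$, but changes the area only by $\zeta^2$. So a mismatch of size $\xi$ can be absorbed at the cost $\xi^2/J^2$, which is negligible against the bending energy $\xi^2$. In the blow-up limit the continuity constraint disappears, and each side solves the problem of a plate with a free edge (Proposition \ref{discr}).

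The remaining ingredients have well-known models. The proof of (A) follows the compactness scheme of \cite{DCL,CCI}, with the approximation theorem of \cite{CCS} applied twice. The Lipschitz approximation and the excess decay follow the pattern of minimal surface theory, as in \cite[Chapter 8]{AFP}. The normalized jump is adapted from \cite{David,FLS}, and the extension of $u$ from both sides of a stopping time region is in the spirit of \cite{LL}.

\section{Notation}
We set $d=n-1$ and $\HH=\HH^{d}$, and write $x=(x',x_n)$ and $\pi(x)=x'$. Open balls are denoted by $B_r(x)$ in $\R^n$ and by $B'_r(z)$ in $\R^d$; the center is omitted when it is $0$. We put
$$Z_\rho=B'_\rho\times(-\rho,\rho),\qquad Z^\pm_\rho=Z_\rho\cap\{\pm x_n>0\}.$$
Lebesgue measure in $\R^n$ or $\R^d$ is written $|A|$, and $\partial^*A$ is the essential boundary. For an affine function $a$ we let $\|a\|=\sup_{B_1}|a|$. If $M$ is countably rectifiable with normal $\nu_M$, the area formula reads
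\begin{equation}\label{area}
\int_M|\nu_M\cdot e_n|\,d\HH=\int_{\R^d}\#\big(M\cap\pi^{-1}(z)\big)\,dz .
\end{equation}
For $w\in GSBV$, the set $S_w$ consists of the points without an approximate limit in $[-\infty,\infty]$, and $\nabla w$ is the approximate gradient \cite[Section 4.5]{AFP}. Constants $c,C$ depend only on $n,\alpha,\beta$ unless indicated otherwise. We pass to subsequences without relabeling.

\section{Notion of solution and preliminaries}
Suppose that $u$ and all $\partial_iu$ belong to $GSBV(\Omega)$. We write $S_{\nabla u}=\bigcup_iS_{\partial_iu}$ and
$$\Gamma_0=S_u,\qquad\Gamma_1=S_{\nabla u}\setminus S_u,\qquad S=\Gamma_0\cup\Gamma_1,$$
$$b(u)=|\nabla^2u|^2+\kappa|u-g|^2,\qquad\mu_u=\alpha\HH\rest\Gamma_0+\beta\HH\rest\Gamma_1,\qquad E(u;A)=\int_Ab(u)+\mu_u(A).$$
Let $X(\Omega)$ be the class of such functions with locally finite energy. This is the local version of the class used in \cite{CLT96}.

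\begin{definition}
A function $u\in X(\Omega)$ is a \emph{minimizer} if $E(u;A)\le E(v;A)$ for every compact $A\subset\Omega$ and every $v\in X(\Omega)$ that equals $u$ outside $A$.
\end{definition}

We use some standard facts, obtained by applying \cite[Chapters 3 and 4]{AFP} to truncations. The class $X(\Omega)$ is stable under pasting along sets of finite perimeter. The set $S$ is countably rectifiable. On almost every line of a given direction, $u$ is piecewise $H^2$ and $\nabla u$ is piecewise $H^1$, with break points in $S$, and $u$ is continuous outside $S_u$. Consequently $u$ and $\nabla u$ have finite one-sided approximate limits at $\HH$-almost every point of $S$. The two limits of $u$ differ on $\Gamma_0$, and those of $\nabla u$ differ on $\Gamma_1$.

The function $r^{-3/2}u(x+r\,\cdot)$ is again a minimizer, with $\kappa r^4$ and $r^{-3/2}g(x+r\,\cdot)$ in place of $\kappa$ and $g$. The quantities
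$$h(r)=\kappa r^4+\kappa r\|g\|_\infty^2,\qquad\Phi(x,r)=r^{-d}E(u;B_r(x))$$
are invariant under this scaling, and $h(\theta r)\le\theta h(r)$ for $\theta\le1$. Balls will always be compactly contained in the domain of the minimizer. Replacing $u$ by $0$ in a ball gives
\begin{equation}\label{upper}
\Phi(x,r)\le C\qquad\text{if }h(r)\le1 .
\end{equation}

\begin{lemma}\label{replace}
Let $R\in[1/2,1]$ and $w\in GSBV(B_R)$, with $\nabla w\in L^2$ and $s=\HH(S_w)\le c$. Then there are a set $N$ and a function $\hat w\in H^1(B_{9R/10})$, equal to $w$ outside $N$, such that
$$\HH(\partial^*N)\le Cs,\qquad|N|\le Cs^{n/d},\qquad\|\nabla\hat w\|_{L^2}\le C\|\nabla w\|_{L^2}.$$
\end{lemma}
\begin{proof}
We use \cite[Theorem 3.2]{CCS}. It states that if $v\in GSBD^2(B_R)$ has a jump set of measure $s\le c$, then $v$ coincides outside a set $N$ with $\HH(\partial^*N)\le Cs$ with a field $\hat v\in H^1(B_{9R/10};\R^n)$, whose symmetrized gradient has at most twice the $L^2$-norm of that of $v$.

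Take $v=we_1$. The isoperimetric inequality bounds $|N|$. By Korn's inequality, $\|\nabla\hat v-A\|_{L^2}\le C\|\nabla w\|_{L^2}$ for a constant matrix $A$. Since $\nabla\hat v=e_1\otimes\nabla w$ on at least half of the ball, $|A|\le C\|\nabla w\|_{L^2}$. Let $\hat w$ be the first component of $\hat v$.
\end{proof}

\begin{lemma}\label{dcl}
There is a constant $C_1$ such that for each $\theta\in(0,1/2)$ there is $\varepsilon>0$ with the following property. If $u$ is a minimizer, $\HH(S\cap B_r(x))\le\varepsilon r^d$ and $h(r)\le\varepsilon$, then
$$\Phi(x,\theta r)\le C_1\theta\,\Phi(x,r)+\varepsilon^{-1}\theta^{-d}h(r).$$
\end{lemma}
\begin{proof}
Suppose that this fails in $B_1$ for minimizers $u_j$ and $\varepsilon=1/j$. Put $\xi_j^2=E(u_j;B_1)$ and $s_j=\HH(S_j\cap B_1)$. Then $h_j(1)<\xi_j^2/j$, $s_j\le C\xi_j^2$ and $s_j\to0$. In particular $\kappa_j\to0$, and $\sqrt{\kappa_j}\,g_j/\xi_j\to0$ uniformly. Let $v_j=u_j/\xi_j$.

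Apply Lemma \ref{replace} to each $\partial_iv_j$. This gives a set $N_j'$ and an affine function $\ell_j$ such that $\nabla(v_j-\ell_j)$ coincides outside $N_j'$ with a field $q_j$ that is bounded in $H^1(B_{9/10})$. Apply the lemma again to $(v_j-\ell_j)\chi_{\R^n\setminus N_j'}$, and adjust the constant term of $\ell_j$. We obtain a set $N_j\supset N_j'$ and functions $w_j$, bounded in $H^1(B_{4/5})$, with
$$v_j-\ell_j=w_j\ \text{ and }\ \nabla w_j=q_j\ \text{ outside }N_j,\qquad\HH(\partial^*N_j)\le C\xi_j^2,\qquad|N_j|=o(\xi_j^2).$$
We may assume that $w_j\to w$ and $q_j\to q$, weakly in $H^1$ and strongly in $L^2$. As $|N_j|\to0$, we have $q=\nabla w$, so $w\in H^2(B_{4/5})$. The functions $\sqrt{\kappa_j}\,v_j$ are bounded in $L^2$, so we may assume that $\sqrt{\kappa_j}\,\ell_j$ converges to an affine function $a$.

Let $\lambda$ and $\lambda'$ be weak-$*$ limits of $\xi_j^{-2}E(u_j;\cdot)$ and $\xi_j^{-2}\HH\rest\partial^*N_j$. By lower semicontinuity,
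\begin{equation}\label{lsc0}
\lambda\ge(|\nabla^2w|^2+a^2)\,dx\qquad\text{in }B_{4/5}.
\end{equation}
Let $\rho<4/5$ satisfy $(\lambda+\lambda')(\partial B_\rho)=0$, let $\psi\in C^\infty_c(B_\rho)$, and let $t>0$ be small. Take a cut-off function $\phi\in C_c^\infty(B_{\rho+t})$ equal to $1$ on $B_\rho$. Choose $\rho_j\in(\rho+t,\rho+2t)$ such that $\partial B_{\rho_j}$ meets $S_j\cup\partial^*N_j$ in a null set, and meets the set of density points of $N_j$ in measure at most $|N_j|/t$. We replace $u_j$ in $B_{\rho_j}$ by
$$\xi_j\big(\ell_j+\phi\,(w+\psi)+(1-\phi)z_j\big),\qquad z_j=w_j\chi_{\R^n\setminus N_j}.$$
This function and its gradient are each obtained by pasting two $H^1$-functions along $N_j$. Up to null sets, the discontinuities of the competitor in $\overline{B}_{\rho_j}$ therefore lie in $\partial^*N_j\setminus B_\rho$ and in a subset of $\partial B_{\rho_j}$ of measure $o(\xi_j^2)$. Since $z_j\to w$ and $\nabla z_j\to\nabla w$ in $L^2$, the terms containing derivatives of $\phi$ vanish in the limit. Minimality gives
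$$\lambda(B_\rho)\le\int_{B_\rho}\big(|\nabla^2(w+\psi)|^2+a^2\big)+C(\lambda+\lambda')(\overline B_{\rho+2t}\setminus B_\rho).$$
Let $t\to0$. It follows that equality holds in \eqref{lsc0} and that $w$ is biharmonic. Thus $\lambda(\overline B_\theta)\le C\theta^n$. But our assumption gives $\lambda(\overline B_\theta)\ge C_1\theta^n$, a contradiction if $C_1>C$.
\end{proof}

\begin{theorem}\label{density}
There are $c_0,h_0>0$ such that for every minimizer $u$ the set $K=\Omega\cap\overline S$ satisfies
$$\HH(S\cap B_r(x))\ge c_0r^d\qquad\text{whenever }x\in K\text{ and }h(r)\le h_0 .$$
Moreover $\HH(K\setminus S)=0$ and $u\in C^3(\Omega\setminus K)$.
\end{theorem}
\begin{proof}
Choose $\theta_1$ with $C_1\theta_1\le1/2$, and let $\varepsilon_1$ be given by Lemma \ref{dcl}. Let $h_0$ be small and $h(r)\le h_0$. If $\Phi(y,r)\le\beta\varepsilon_1$, the lemma applies and gives $\Phi(y,\theta_1r)\le\beta\varepsilon_1$. It then applies at all scales $\theta_1^kr$, and so $\Phi(y,t)\to0$ as $t\to0$.

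By \eqref{upper} and Lemma \ref{dcl} with a smaller parameter $\theta_2$, there is $c>0$ such that $\HH(S\cap B_r(y))\le cr^d$ implies $\Phi(y,\theta_2r)\le\beta\varepsilon_1$.

Suppose now that $\HH(S\cap B_r(x))\le c(r/2)^d$. Then $S$ has density zero at every point of $B_{r/2}(x)$, so $\HH(S\cap B_{r/2}(x))=0$. In this ball $u$ is therefore an $H^2$-solution of $\Delta^2u=\kappa(g-u)$, and hence of class $C^3$. In particular $x\notin K$. This proves the lower bound and the smoothness outside $K$. Finally $\HH(K\setminus S)=0$, because $S$ has density zero at $\HH$-almost every point of its complement.
\end{proof}

In the strong formulation one minimizes $\int b(v)+\alpha\HH(K_0)+\beta\HH(K_1\setminus K_0)$. Here $K_0,K_1$ are Borel sets with relatively closed union, and $v$ is $C^2$ outside $K_0\cup K_1$ and approximately continuous outside $K_0$.

\begin{corollary}\label{strong}
If $\Omega$ is bounded and $\kappa>0$, the strong problem has a minimizer.
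\end{corollary}
\begin{proof}
Let $(K_0,K_1,v)$ have finite energy. A $C^2$-function $f$ on an interval $I$ is either monotone or has a critical point, so $\int_{\{|f|<M\}}|f'|\le2M+|I|\int_I|f''|$. By slicing, the truncations of $v$ have integrable gradient. By \cite[Proposition 4.4]{AFP}, applied to the truncations of $v$ and $\partial_iv$, we get $v\in X(\Omega)$. Since $\alpha\ge\beta$, the value $E(v;\Omega)$ does not exceed the strong energy.

Conversely, a weak minimizer $u$ exists by \cite{CLT96}. Let $K_0$ be the union of $S_u$ and the null set on which the approximate limit of $u$ is infinite. By Theorem \ref{density}, $(K_0,K\setminus K_0,u)$ is admissible and has energy $E(u;\Omega)$.
\end{proof}

\section{Flatness classes}
From now on $\alpha<2\beta$. We treat jumps and creases together by means of a \emph{type} $\tau\in\{0,1\}$. Let $\gamma=\alpha$ if $\tau=0$, and $\gamma=\beta$ if $\tau=1$. We put
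$$K^\tau=\Gamma_\tau,\quad c_*=\min\{\alpha-\beta,\beta-\alpha/2\}\quad\text{if }\alpha>\beta;\qquad K^\tau=K,\quad c_*=1\quad\text{if }\alpha=\beta .$$
The case $\tau=1$, $\alpha>\beta$ will be called the \emph{constrained case}. In all other cases $\gamma=\alpha$. For a unit vector $\nu$ we define the excess measure and the excess by
$$\lambda_\nu=b(u)\,dx+\gamma\,(1-|\nu_K\cdot\nu|)\,\HH\rest K^\tau+c_*\HH\rest(K\setminus K^\tau),$$
$$\ex(x,r,\nu)=r^{-d}\lambda_\nu(B_r(x)).$$
The constant $\sigma\in(0,1/40]$ in the next definition will be fixed in Theorem \ref{height}.

\begin{definition}\label{flat}
Let $\varepsilon\le h_0$. We write $u\in F_\tau(\varepsilon)$ in $B_r(x)$ in direction $\nu$ if
\begin{enumerate}
\item $u$ is a minimizer near $\overline B_r(x)$, and $x\in K$;
\item $|(y-x)\cdot\nu|\le\sigma r$ for all $y\in K\cap B_r(x)$;
\item $\ex(x,r,\nu)+h(r)\le\varepsilon$.
\end{enumerate}
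In this case $\ell^\pm=\ell^\pm_{x,r,\nu}$ denotes the $L^2$-projection of $u$ onto the affine functions in $B_{r/8}(x\pm r\nu/4)$. We put $D=\ell^+-\ell^-$ and
$$J_0(x,r,\nu)=r^{-3/2}\inf_{B_r(x)}|D|,\qquad J_1(x,r,\nu)=r^{-1/2}|\partial_\nu D| .$$
\end{definition}

In the next two lemmas $u\in F_\tau(\varepsilon)$ in $B_1$ in direction $e_n$, and $\omega=\int_{B_1}b(u)$.

\begin{lemma}\label{compare}
Let $R\in[1/2,2/3]$, and let $f^-\le f^+$ be $1$-Lipschitz functions on $B'_R$ with $|f^\pm|\le1/10$ and $K\cap Z_R\subset\{f^-\le x_n\le f^+\}$.

\emph{(a)} There are $U^\pm\in H^2(Z_R)$ with $U^\pm=u$ in $\{\pm(x_n-f^\pm)>0\}$ and
$$\|U^\pm-\ell^\pm\|_{H^2}^2\le C\omega .$$
Moreover $\kappa\|\ell^\pm\|^2\le C(\omega+h(1))$.

\emph{(b)} Let $\rho<R$, let $f$ be Lipschitz, and suppose that $|f|,|f^\pm|<\rho$. Let $V^\pm\in H^2(Z_R)$ be equal to $U^\pm$ near $\partial Z_\rho$. Let $Y\subset B_\rho'$ be the set over which the traces of $V^+$ and $V^-$ on the graph of $f$ differ. Then
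\begin{align*}
E(u;Z_\rho)\le{}&\int_{Z_\rho\cap\{x_n>f\}}b(V^+)+\int_{Z_\rho\cap\{x_n<f\}}b(V^-)\\
&+\int_{B'_\rho}\big(\beta+(\alpha-\beta)\chi_Y\big)\sqrt{1+|\nabla f|^2}\\
&+\alpha\int_{\partial B'_\rho}\big(\max\{f,f^+\}-\min\{f,f^-\}\big)\,d\HH^{d-1}.
\end{align*}
\end{lemma}
\begin{proof}
The sets $Z_R\cap\{\pm(x_n-f^\pm)>0\}$ are Lipschitz domains with uniform constants, and they contain $B_{1/8}(\pm e_n/4)$. Poincar\'e's inequality and Stein's extension theorem \cite[Chapter VI]{Stein} give $U^\pm$. The last estimate in (a) holds because $\|\ell^\pm\|\le C\|u\|_{L^2(B_{1/8}(\pm e_n/4))}$.

For (b), replace $u$ in $Z_\rho$ by $V^+$ above the graph of $f$ and by $V^-$ below it. The last integral is the area of a vertical wall that contains all discontinuities of this competitor on $\partial Z_\rho$.
\end{proof}

\begin{lemma}\label{lines}
Let $L_z=\{z\}\times(-2/3,2/3)$. There is a function $m$ with $\int m^2\le C\omega$ such that the following holds for almost every $z\in B'_{2/3}$.

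\emph{(a)} At the points of $L_z$ lying below all of $L_z\cap K$ we have $|u-\ell^-|+|\nabla(u-\ell^-)|\le m(z)$. The same holds for $\ell^+$ at the points lying above all of $L_z\cap K$.

\emph{(b)} If $L_z\cap K$ is empty, then $|D|+|\nabla D|\le2m(z)$ on $L_z$. If $L_z\cap K$ is a single point $x\notin S_u$, then $|D(x)|\le2m(z)$.
\end{lemma}
\begin{proof}
Let $m(z)$ be a suitable multiple of
$$\sum_\pm\big(|u-\ell^\pm|+|\nabla(u-\ell^\pm)|\big)(z,\pm1/4)+\int_{L_z}|\nabla^2u| .$$
The bound on $m$ follows from Lemma \ref{compare}(a) with $f^\pm=\pm\sigma$ and the trace theorem. Integration along $L_z$ gives (a). Part (b) follows, since $u$ is continuous on $L_z\setminus S_u$.
\end{proof}

The third lemma finds the place where two given branches can be joined by a crease.

\begin{lemma}\label{crease}
Let $R\in[1/2,2/3]$. Let $D$ be an affine function whose zero set is the graph of a function $f_D$, with $|f_D|\le1/20$ on $B'_R$ and $|\nabla f_D|\le1/4$. Let $W\in H^2(Z_R)$ and $\zeta=\|W\|_{H^2}/|\partial_nD|$. Then there are a set $A\subset B'_R$ and a $1$-Lipschitz function $f$ such that $f(z)$ is the only zero of $(D+W)(z,\cdot)$ for every $z\in A$, and
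$$|B'_R\setminus A|+\|f-f_D\|^2_{H^1(B'_R)}\le C\zeta^2 .$$
\end{lemma}
\begin{proof}
We may assume that $D=x_n-f_D(x')$. Extend $W$ to $H^2(\R^n)$ and put $k(z)=\sup_t(|W|+|\nabla W|)(z,t)$. By the one-dimensional Sobolev inequality, $W(z,\cdot)$ is $C^1$ for almost every $z$, and $\|k\|_{L^2}\le C\zeta$. Let $k^*$ be the maximal function of $k$. Outside a null set we have $k\le k^*$ and
$$|W(z,t)-W(y,t)|\le C|z-y|\,(k^*(z)+k^*(y))\qquad\text{for all }t .$$
For rational $t$ this is the usual pointwise inequality for Sobolev functions, and it extends to all $t$ by continuity.

Let $A$ be the set $B_R'\cap\{k^*\le c\}$ with this null set removed, where $c$ is small. Then $|B'_R\setminus A|\le C\zeta^2$. For $z\in A$ the function $(D+W)(z,\cdot)$ has derivative at least $1/2$, so it has a unique zero $f(z)$. The difference $e=f-f_D$ satisfies $e(z)=-W(z,f(z))$. Hence $|e|\le k$, and for $y,z\in A$
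$$|e(z)-e(y)|\le C|z-y|\,(k^*(z)+k^*(y))+k(y)\big(|e(z)-e(y)|+|z-y|\big).$$
After absorption, $|e(z)-e(y)|\le C|z-y|(k^*(z)+k^*(y))\le|z-y|/2$. Extend $e$ to a $1/2$-Lipschitz function bounded by $c$. Then $|e|+|\nabla e|\le Ck^*$ almost everywhere in $A$, and the estimate follows.
\end{proof}

\section{Small excess implies flatness}
The next theorem shows that the initial flatness $\sigma$ improves to any prescribed flatness once the excess is small. It also locates a crease at the intersection of the two affine branches.

\begin{theorem}\label{height}
If $\sigma=\sigma(n,\alpha,\beta)$ is small enough, then for each $\eta>0$ there is $\delta>0$ such that $u\in F_\tau(\delta)$ in $B_1$ in direction $e_n$ implies the following.

\emph{(i)} $|x_n|\le\eta$ on $K\cap Z_{5/8}$, and $\operatorname{dist}((z,0),K)\le\eta$ for all $z\in B'_{5/8}$.

\emph{(ii)} Suppose in addition that $c_*\HH(S_u\cap B_1)\le\delta$, which is automatic in the constrained case. Then $\{D=0\}$ is the graph of an affine function $f_D$ with $|f_D|\le\eta$ on $B'_1$.
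\end{theorem}
\begin{proof}
It suffices to take $u_j\in F_\tau(\delta_j)$ with $\delta_j\to0$ and to prove the conclusions along a subsequence. We may assume that $\mu_{u_j}\weak\mu$ in $B_1$. By Theorem \ref{density}, the sets $K_j$ converge locally in the Hausdorff sense to $K_\infty=\operatorname{supp}\mu$. Moreover $0\in K_\infty$, and
\begin{equation}\label{limdens}
\mu(B_t(y))\ge c_1t^d\qquad\text{for }y\in K_\infty\cap\overline Z_{2/3},\ t\le1/10 .
\end{equation}
Unless indicated, the constants below do not depend on $\sigma$.

\smallskip\noindent\textbf{Step 1 (Two rough comparisons).}
Lemma \ref{compare} with $f^\pm=\pm\sigma$, $f=0$ and $V^\pm=U_j^\pm$ gives
\begin{equation}\label{lesstwo}
\limsup_j\HH(K_j\cap Z_{1/2})\le\frac\alpha\beta|B'_{1/2}|+C\sigma<2|B'_{1/2}|
\end{equation}
for small $\sigma$. Next, replace $u_j$ in $Z_{1/2}$ by $\psi U_j^++(1-\psi)U_j^-$, where $\psi(x_n)$ is smooth, equal to $1$ for $x_n\ge\sigma$ and to $0$ for $x_n\le-\sigma$. This gives
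$$c\le E(u_j;Z_{1/2})\le C\sigma+C(\sigma)\big(\delta_j+\|D_j\|^2\big).$$
So if $\sigma$ is small, then for large $j$
\begin{equation}\label{nondeg}
|D_j|+|\nabla D_j|\ge\|D_j\|/2\ge c(\sigma)>0\qquad\text{in }B_1 .
\end{equation}

\smallskip\noindent\textbf{Step 2 (The limit contains a plane).}
Let $w_j=u_j-\ell_j^-$ and
$$\Psi_j=\min\big\{1,\ \delta_j^{-1/5}|\nabla w_j|+\delta_j^{-1/10}|w_j|\big\}.$$
Outside $K_j$ we have $|\nabla\Psi_j|\le\delta_j^{-1/5}|\nabla^2u_j|+\delta_j^{1/10}$, and this tends to $0$ in $L^2$. Thus $\Psi_j\in SBV(Z_{2/3})$, with jumps only on $K_j$. By the compactness and semicontinuity theorems in $SBV$ \cite[Theorems 4.7 and 4.8]{AFP}, $\Psi_j\to\Psi$ in $L^1$, where $\Psi\in SBV$, $\nabla\Psi=0$ and
\begin{equation}\label{lscS}
\HH(S_\Psi\cap V)\le\liminf_j\HH(K_j\cap V)\qquad\text{for open }V\subset Z_{2/3}.
\end{equation}
For $i<n$, the $i$-th distributional derivative of $\Psi_j$ has mass at most $o(1)+\int_{K_j\cap Z_{2/3}}|\nu_{K_j}\cdot e_i|$. This tends to $0$ with the excess. Hence $\Psi$ is a step function of $x_n$.

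By Lemma \ref{lines}(a) and \eqref{nondeg}, $\Psi=0$ for $x_n<-\sigma$ and $\Psi=1$ for $x_n>\sigma$. By \eqref{lesstwo} and \eqref{lscS} there is only one step. So $\Psi=\chi_{\{x_n>t_0\}}$ for some $|t_0|\le\sigma$. Let $P=\{x_n=t_0\}$. Since $\HH(B_1\cap K_j\setminus K_j^\tau)\to0$, inequality \eqref{lscS} yields
\begin{equation}\label{plane}
\mu\ge\gamma\HH\rest P\qquad\text{in }Z_{2/3}.
\end{equation}

\smallskip\noindent\textbf{Step 3 (Position of a crease).}
In this step we assume that $\HH(S_{u_j}\cap B_1)\to0$. Let $T_j$ be the set of $z\in B'_{1/2}$ such that $m_j(z)\le\delta_j^{1/4}$ and such that $L_z$ misses $S_{u_j}$ and meets $K_j$ at most once. By \eqref{area} and \eqref{lesstwo}, $\liminf|T_j|>0$.

By Lemma \ref{lines} and \eqref{nondeg}, for almost every $z\in T_j$ there is exactly one point $(z,s_j(z))\in L_z\cap K_j$. Below this point $\Psi_j\le\delta_j^{1/20}$, above it $\Psi_j=1$, and at the point itself $|D_j|\le2\delta_j^{1/4}$. The convergence of $\Psi_j$ therefore gives $\int_{T_j}|s_j-t_0|\to0$.

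Let $\bar D$ be a limit of $D_j/\|D_j\|$. Then $\int_{T_j}|\bar D(z,t_0)|\,dz\to0$. As $\bar D$ is affine, it is a nonzero multiple of $x_n-t_0$. Hence
\begin{equation}\label{where}
f_{D_j}\to t_0\quad\text{uniformly on }B'_1,\qquad\liminf_j|\partial_nD_j|>0 .
\end{equation}

\smallskip\noindent\textbf{Step 4 (The limit contains nothing else).}
Let $M(\rho)=\mu(Z_\rho)-\gamma|B'_\rho|$ for $\rho\in[1/2,2/3]$. By \eqref{plane}, $M$ is nondecreasing and $M(\rho)\ge\mu(Z_\rho\setminus P)$. Suppose that $\varphi$ is $1$-Lipschitz, that $0\le\varphi\le2\sigma$, and that $|x_n-t_0|\le\varphi(x')$ on $K_\infty\cap\overline Z_R$. We claim that
\begin{equation}\label{wall}
M(\rho)\le2\alpha\int_{\partial B'_\rho}\varphi\,d\HH^{d-1}\qquad\text{for }\rho<R .
\end{equation}
To see this, apply Lemma \ref{compare} with $f^\pm=t_0\pm(\varphi+t)$ and $V^\pm=U_j^\pm$, and let $j\to\infty$ and then $t\to0$. If $\gamma=\alpha$, we take $f=t_0$. In the constrained case we take the function given by Lemma \ref{crease} for $D_j$ and $W=U_j^+-U_j^--D_j$. By \eqref{where} we have $\zeta\to0$, so this function tends to $t_0$ uniformly and in $H^1$, and $|Y|\to0$. This proves \eqref{wall}. The choice $\varphi=2\sigma$ gives $M(2/3)\le C\sigma$.

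Let $\Lambda\ge2$ be a large constant. Suppose that
\begin{equation}\label{induct}
M(R)\le c_1(a/\Lambda)^d
\end{equation}
for some $R\in[5/8,2/3]$ and $0<a\le1/100$. For $y\in K_\infty\cap\overline Z_{R-a}$ let $r_y=|y_n-t_0|$. The ball of radius $\min\{r_y,a\}$ about $y$ lies in $Z_R\setminus P$, so \eqref{limdens} gives $r_y\le a/\Lambda$. Put
$$\varphi(z)=\sup_y\max\{r_y-|z-y'|,0\}.$$
The set $\{\varphi>0\}$ is the union of the balls $B'_{r_y}(y')$. By Vitali's lemma and \eqref{limdens}, its measure is at most $CM(R)$. Hence $\int\varphi\le CaM(R)/\Lambda$. Averaging \eqref{wall} over $\rho\in(R-2a,R-a)$, we obtain
$$M(R-2a)\le CM(R)/\Lambda\le2^{-d}M(R)$$
if $\Lambda$ is large. So \eqref{induct} holds with $(R-2a,a/2)$ in place of $(R,a)$.

For small $\sigma$, \eqref{induct} holds with $R=2/3$ and $a=1/100$. By iteration $M(R_*)=0$, where $R_*=2/3-1/25>5/8$. Thus $K_\infty=P$ in $Z_{R_*}$, and $t_0=0$ because $0\in K_\infty$. This proves (i), and \eqref{where} proves (ii).
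\end{proof}

\section{Inhomogeneous blow-up}
In this section and the next we consider minimizers $u_j$ that satisfy conditions (1) and (2) of Definition \ref{flat} in $B_1$ in direction $e_n$, together with
\begin{equation}\label{seq}
0<\xi_j^2:=\ex_j(0,1,e_n)\to0,\qquad h_j(1)=o(\xi_j^2),\qquad J^j:=J_\tau^{u_j}(0,1,e_n)\to\infty .
\end{equation}
We write $\lambda_j$ for the excess measure of $u_j$ in direction $e_n$.

\begin{lemma}\label{lip}
For large $j$ there are $1$-Lipschitz functions $f_j^-\le f_j^+$ on $B'_{1/2}$, tending to $0$ uniformly, with $K_j\cap Z_{1/2}\subset\{f_j^-\le x_n\le f_j^+\}$. There is also a Borel set $G_j\subset K_j\cap Z_{1/2}$, contained in both graphs, such that
$$\HH(K_j\cap Z_{1/2}\setminus G_j)+|B'_{1/2}\setminus\pi(G_j)|+\int_{B'_{1/2}}|\nabla f_j^+|^2\le C\xi_j^2 .$$
\end{lemma}
\begin{proof}
Let $\delta$ correspond to $\eta=\sigma/2$ in Theorem \ref{height}, and put
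$$G_j=\{x\in K_j\cap Z_{1/2}:\ \ex_j(x,t,e_n)\le\delta/2\ \text{ for all }t\le1/8\}.$$
Every other point of $K_j\cap Z_{1/2}$ is the center of a ball of radius $t$ with $t^d\le C\lambda_j(B_t(x))$. Vitali's lemma and \eqref{upper} give the bound on the first term.

By Theorem \ref{height}, $\eta_j:=\sup_{K_j\cap Z_{5/8}}|x_n|\to0$. So for large $j$ and $x\in G_j$ we have $u_j\in F_\tau(\delta)$ in $B_{1/8}(x)$ in direction $e_n$. By the same theorem and induction, this holds in all the balls $B_{2^{-k}}(x)$, $k\ge3$. It follows that
$$|y_n-x_n|\le|y'-x'|\qquad\text{for }x\in G_j,\ y\in K_j\cap Z_{1/2}.$$
We may therefore take
$$f_j^\pm(z)=\pm\min\Big\{\eta_j,\ \inf_{x\in G_j}\big(\pm x_n+|z-x'|\big)\Big\}.$$
By Lemma \ref{lines}(b), almost every $z$ for which $L_z$ misses $K_j$ satisfies $2m_j(z)\ge J^j\ge1$. These $z$ have measure at most $C\xi_j^2$, which bounds the second term. Finally, $\nu_{K_j}$ is normal to the graph almost everywhere on $G_j$, so
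\begin{equation}\label{tilt}
\int_G(1-|\nu_{K_j}\cdot e_n|)\,d\HH=\int_{\pi(G)}\Big(\sqrt{1+|\nabla f_j^+|^2}-1\Big)\qquad\text{for Borel sets }G\subset G_j .
\end{equation}
Since $|\nabla f_j^+|\le1$, this bounds the third term.
\end{proof}

Let $U_j^\pm\in H^2(Z_{1/2})$ be the extensions of Lemma \ref{compare} associated with $f_j^\pm$, and let $c_j$ be the mean value of $f_j^+$. Along a subsequence,
$$p_j:=\frac{f_j^+-c_j}{\xi_j}\weak p\ \text{ in }H^1(B'_{1/2}),\qquad w_j^\pm:=\frac{U_j^\pm-\ell_j^\pm}{\xi_j}\weak w^\pm\ \text{ in }H^2(Z_{1/2}),$$
and $\sqrt{\kappa_j}\,\ell_j^\pm/\xi_j$ converges to an affine function $a^\pm$. The norms of all these limits are at most $C$. We define
$$I_\rho(p,w^\pm)=\frac\gamma2\int_{B'_\rho}|\nabla p|^2+\sum_\pm\int_{Z_\rho^\pm}\big(|\nabla^2w^\pm|^2+|a^\pm|^2\big).$$

\begin{lemma}\label{lsc}
For $\rho<1/2$ we have $\liminf_j\xi_j^{-2}\lambda_j(Z_\rho)\ge I_\rho(p,w^\pm)$.
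\end{lemma}
\begin{proof}
Fix $t>0$. For large $j$ we have $u_j=U_j^\pm$ in $Z_\rho\cap\{\pm x_n>t\}$. Moreover $\sqrt{\kappa_j}(U_j^\pm-g_j)/\xi_j\to a^\pm$ in $L^2$, by \eqref{seq}. Weak lower semicontinuity therefore handles the bulk term in these sets.

Let $H_j=\pi(G_j\cap K_j^\tau)\cap\{|\nabla f_j^+|\le t\}$. Then $|B'_{1/2}\setminus H_j|\to0$, so $\chi_{H_j}\nabla p_j\weak\nabla p$. By \eqref{tilt}, the surface part of $\xi_j^{-2}\lambda_j(Z_\rho)$ is at least $\frac\gamma2(1-t^2)\int_{H_j\cap B'_\rho}|\nabla p_j|^2$. Let $j\to\infty$ and then $t\to0$.
\end{proof}

\section{Scaling discrepancy and the equations for the limit}
We now show that no excess is lost in the blow-up, and that $w^+$ and $w^-$ are not coupled, even along a crease.

\begin{proposition}\label{discr}
The function $p$ is harmonic, and
\begin{equation}\label{free}
\int_{Z^\pm_{1/2}}\nabla^2w^\pm:\nabla^2\psi=0\qquad\text{for all }\psi\in C_c^\infty(Z_{1/2}).
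\end{equation}
Moreover $\xi_j^{-2}\lambda_j(Z_\rho)\to I_\rho(p,w^\pm)$ for every $\rho<1/2$.
\end{proposition}
\begin{proof}
Let $\Theta$ be a weak-$*$ limit of the measures
$$\big(|\nabla^2w_j^+|^2+|\nabla^2w_j^-|^2\big)\,dx+|\nabla p_j|^2\,\HH\rest\{x_n=0\}.$$
The proof rests on three claims.

\smallskip\noindent\textsl{Claim 1:} Locally uniformly in $\rho\in(0,1/2)$,
$$E(u_j;Z_\rho)\ge\gamma|B'_\rho|+\lambda_j(Z_\rho)-o(\xi_j^2).$$

\noindent\textsl{Claim 2:} In the constrained case $p$ is affine, and $\nabla f_{D_j}/\xi_j\to\nabla p$.

\smallskip\noindent\textsl{Claim 3:} Let $\rho<1/2$ with $\Theta(\partial Z_\rho)=0$. Let $\psi^\pm\in C_c^\infty(Z_\rho)$ and $\psi^0\in C_c^\infty(B'_\rho)$, with $\psi^0=0$ in the constrained case. Then
$$\limsup_j\xi_j^{-2}\lambda_j(Z_\rho)\le I_\rho(p+\psi^0,w^\pm+\psi^\pm).$$

\noindent\textsl{Proof of Claim 1.}
Let $N_0(z)$ and $N_1(z)$ be the numbers of jump points and of crease points of $u_j$ on $L_z$. By \eqref{area} and the choice of $c_*$, for large $j$,
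$$E(u_j;Z_\rho)-\lambda_j(Z_\rho)\ge\begin{cases}\gamma\int_{B'_\rho}(N_0+N_1/2)&\text{if }\tau=0\text{ and }\alpha>\beta,\\[2pt]\gamma\int_{B'_\rho}(N_0+N_1)&\text{otherwise.}\end{cases}$$
At almost every $z$ where the integrand is less than $1$, Lemma \ref{lines}(b) gives $2m_j(z)\ge J^j$. These $z$ have measure at most $C(\xi_j/J^j)^2=o(\xi_j^2)$.

\smallskip\noindent\textsl{Proof of Claim 2.}
Let $Q_j=\pi(G_j)\setminus\pi(S_{u_j}\cap B_1)$. In the constrained case the excess controls $\HH(S_{u_j}\cap B_1)$, so $|B'_{1/2}\setminus Q_j|\le C\xi_j^2$. For almost every $z\in Q_j$, the function $u_j(z,\cdot)$ is continuous, and it equals $U_j^+$ above $f_j^+(z)$ and $U_j^-$ below. Hence
\begin{equation}\label{match}
(U_j^+-U_j^-)(z,f_j^+(z))=0\qquad\text{for almost every }z\in Q_j .
\end{equation}
By Theorem \ref{height}(ii), $f_{D_j}\to0$. Apply Lemma \ref{crease} to $D_j$ and $W=U_j^+-U_j^--D_j$. Here $\zeta\le C\xi_j/J^j=o(\xi_j)$. By \eqref{match}, the resulting function agrees with $f_j^+$ outside a set of measure $C\xi_j^2$. Both functions are $1$-Lipschitz, so
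$$\|\nabla p_j-\nabla f_{D_j}/\xi_j\|_{L^1}\le C\xi_j+C\zeta/\xi_j\to0 .$$
As $\nabla f_{D_j}$ is constant, the claim follows.

\smallskip\noindent\textsl{Proof of Claim 3.}
Fix $t>0$ with $\rho+2t<1/2$. Let $\phi_0$ be a smooth cut-off function equal to $1$ on $[0,\rho]$ and to $0$ on $[\rho+t,\infty)$. Put $\phi(x)=\phi_0(|x'|)\phi_0(|x_n|)$ and
$$V_j^\pm=U_j^\pm+\xi_j\,\phi\,(w^\pm+\psi^\pm-w_j^\pm).$$
We choose the interface $f_j$ as follows.

If $\gamma=\alpha$, take smooth functions $\hat p_j\to p+\psi^0$ in $H^1$ with $\xi_j\|\hat p_j\|_{C^1}\to0$, and let
$$f_j=f_j^++\xi_j\,\phi_0(|x'|)\,(\hat p_j-p_j).$$

In the constrained case, let $f_j$ and $A_j$ be given by Lemma \ref{crease} for $D_j$ and $W=V_j^+-V_j^--D_j$. We have $\|W\|_{H^2}=O(\xi_j)$, so again $\zeta=o(\xi_j)$. The two branches therefore match on the graph of $f_j$, except over a set of measure $o(\xi_j^2)$. By Claim 2, $\nabla f_j/\xi_j\to\nabla p$ strongly in $L^2$. By \eqref{match}, $f_j(z)=f_j^+(z)$ for almost every $z\in A_j\cap Q_j$ with $|z|>\rho+t$.

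In both cases $f_j\to0$ uniformly, and $f_j=f_j^+=f_j^-$ in $\{|z|>\rho+t\}$ outside a set of measure $C\xi_j^2$. By Fubini's theorem there are $\rho_j\in(\rho+t,\rho+2t)$ for which the wall term in Lemma \ref{compare}(b) is $o(\xi_j^2)$.

Since $w_j^\pm\to w^\pm$ in $H^1$ and $p_j\to p$ in $L^2$, the terms containing derivatives of $\phi$ or $\phi_0$ also contribute $o(\xi_j^2)$. Moreover $\sqrt{\kappa_j}(V_j^\pm-g_j)/\xi_j\to a^\pm$ in $L^2$. Using $\sqrt{1+s^2}\le1+s^2/2$ in Lemma \ref{compare}(b), we obtain
\begin{multline*}
\limsup_j\frac{E(u_j;Z_{\rho_j})-\gamma|B'_{\rho_j}|}{\xi_j^2}\\\le I_\rho(p+\psi^0,w^\pm+\psi^\pm)+C\,\Theta(\overline Z_{\rho+2t}\setminus Z_\rho)+Ct .
\end{multline*}
Combine this with Claim 1 at the radii $\rho_j$, and let $t\to0$.

\smallskip\noindent\textsl{Conclusion.}
Claim 3 with $\psi^0=\psi^\pm=0$ and Lemma \ref{lsc} give the convergence for all but countably many $\rho$. It follows for all $\rho$, by monotonicity and the continuity of $I_\rho$ in $\rho$. For general $\psi^0,\psi^\pm$ the same two statements give $I_\rho(p,w^\pm)\le I_\rho(p+\psi^0,w^\pm+\psi^\pm)$. This proves \eqref{free}, and it proves that $p$ is harmonic if $\gamma=\alpha$. In the constrained case $p$ is affine by Claim 2.
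\end{proof}

\begin{corollary}\label{smooth}
We have $|\nabla p|+|\nabla^2p|\le C$ in $B'_{1/4}$, and $|\nabla^2w^\pm|+|a^\pm|\le C$ in $Z^\pm_{1/4}$.
\end{corollary}
\begin{proof}
Only $w^\pm$ requires comment. Problem \eqref{free} is coercive and invariant under horizontal translations. Caccioppoli's inequality for difference quotients therefore bounds all horizontal derivatives of $w^\pm$ in $H^2(Z^\pm_{1/3})$. The equation $\partial_n^4w^\pm=-2\Delta'\partial_n^2w^\pm-(\Delta')^2w^\pm$, where $\Delta'$ is the horizontal Laplacian, then bounds the remaining derivatives. Sobolev's embedding completes the proof.
\end{proof}

\section{Excess improvement and regularity}
We first record how $\ell^\pm$ changes with the ball. Let $u\in F_\tau(\varepsilon)$ in $B_1$ in direction $e_n$, with $|x_n|\le\eta\le\sigma$ on $K\cap Z_{1/2}$. Suppose that $B_{t/8}(y\pm t\nu/4)\subset Z_{1/2}\cap\{\pm x_n>\eta\}$. Since $\ell^\pm_{y,t,\nu}-\ell^\pm$ is a projection of $u-\ell^\pm$, Lemma \ref{compare}(a) gives
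\begin{equation}\label{shift}
\|\ell^\pm_{y,t,\nu}-\ell^\pm\|\le C(t)\ex(0,1,e_n)^{1/2}.
\end{equation}

\begin{lemma}\label{improve}
There is a constant $C_2$ such that for each $\theta\in(0,1/4)$ there is $\varepsilon_\theta>0$ with the following property. Let $u\in F_\tau(\varepsilon_\theta)$ in $B_r(x)$ in direction $\nu$, with $J_\tau(x,r,\nu)\ge1/\varepsilon_\theta$. Then there is a unit vector $\nu'$ such that Definition \ref{flat}(2) holds in $B_{\theta r}(x)$ in direction $\nu'$, and
\begin{align*}
|\nu'-\nu|^2&\le C_2\ex(x,r,\nu),\\
\ex(x,\theta r,\nu')&\le C_2\theta\ex(x,r,\nu)+\varepsilon_\theta^{-1}\theta^{-d}h(r),\\
\sup_{B_r(x)}|\ell^\pm_{x,\theta r,\nu'}-\ell^\pm_{x,r,\nu}|&\le C(\theta)\,r^{3/2}\ex(x,r,\nu)^{1/2}.
\end{align*}
\end{lemma}
\begin{proof}
We may assume that $x=0$, $r=1$ and $\nu=e_n$. For small $\varepsilon_\theta$, the flatness condition and the third estimate follow from the first estimate, Theorem \ref{height} and \eqref{shift}.

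Suppose that the first two estimates cannot be achieved for some $u_j$ and $\varepsilon_\theta=1/j$. In particular $\nu'=e_n$ does not work, so $h_j(1)<\xi_j^2/j$, and \eqref{seq} holds. Put
$$q=\nabla p(0),\qquad\nu_j=\frac{(-\xi_jq,1)}{\sqrt{1+\xi_j^2|q|^2}},$$
and let $\lambda_j'$ be the excess measure of $u_j$ in direction $\nu_j$. Since $|\nu_j-e_n|\le C\xi_j$, the set $K_j\setminus G_j$ contributes $O(\xi_j^3)$ to $(\lambda_j'-\lambda_j)(Z_\theta)$. Therefore
\begin{align*}
(\lambda'_j-\lambda_j)(Z_\theta)&=\gamma\int_{B'_\theta\cap\pi(G_j\cap K_j^\tau)}\bigg(1-\frac{1+\xi_j^2\,q\cdot\nabla p_j}{\sqrt{1+\xi_j^2|q|^2}}\bigg)+O(\xi_j^3)\\
&=\gamma\xi_j^2\int_{B'_\theta}\Big(\frac{|q|^2}2-q\cdot\nabla p\Big)+o(\xi_j^2).
\end{align*}
By Proposition \ref{discr} and Corollary \ref{smooth},
$$\lim_j\frac{\lambda_j'(Z_\theta)}{\xi_j^2}=\frac\gamma2\int_{B'_\theta}|\nabla p-q|^2+\sum_\pm\int_{Z_\theta^\pm}\big(|\nabla^2w^\pm|^2+|a^\pm|^2\big)\le C\theta^n .$$
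If $C_2$ is large, $\nu'=\nu_j$ therefore satisfies both estimates for large $j$. This is a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $\beta\le\alpha<2\beta$. There is $\varepsilon_0=\varepsilon_0(n,\alpha,\beta)>0$ with the following property. Let $u\in F_\tau(\varepsilon_0)$ in $B_r(x)$ in direction $e_n$, with $J_\tau(x,r,e_n)\ge1/\varepsilon_0$. If $\tau=1$, assume also that $|\nabla D|\le2|\partial_nD|$.

Then $K\cap(x+Z_{r/64})$ is the graph of a function on $B'_{r/64}(x')$ that is locally of class $C^{1,s}$ for every $s<1/2$. If $\alpha>\beta$, this graph is contained in $\Gamma_\tau$.
\end{theorem}
\begin{proof}
We may assume that $x=0$ and $r=1$. We first take $s=1/4$, and fix $\theta$ with $C_2\theta\le\theta^{2s}$.

\smallskip\noindent\textbf{Step 1 (Iteration).}
Let $y\in K\cap B_{1/4}$ and $r_k=\theta^k/4$. By Theorem \ref{height}, $u\in F_\tau(C\varepsilon_0)$ in $B_{r_0}(y)$ in direction $\nu_0=e_n$. Choose $\Lambda\ge1$ with $\varepsilon_\theta^{-1}\theta^{-d}+\Lambda\theta\le\Lambda\theta^{2s}$. Each application of Lemma \ref{improve} then reduces $\ex+\Lambda h$ by the factor $\theta^{2s}$.

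As long as the lemma applies, we obtain directions $\nu_k$ and affine functions $\ell_k^\pm=\ell^\pm_{y,r_k,\nu_k}$ with
\begin{equation}\label{decay}
u\in F_\tau(C\varepsilon_0\theta^{2sk})\quad\text{in }B_{r_k}(y)\text{ in direction }\nu_k .
\end{equation}
Let $D_k=\ell_k^+-\ell_k^-$. Summing the other two estimates of the lemma, and using \eqref{shift} for $k=0$, we get
$$|\nu_k-e_n|+|\nabla D_k-\nabla D|+\sup_{B_{r_k}(y)}|D_k-D|\le C\sqrt{\varepsilon_0}.$$
For small $\varepsilon_0$ this implies
\begin{equation}\label{grow}
J_\tau(y,r_k,\nu_k)\ge r_k^{-1/2}/(2\varepsilon_0),\qquad\text{and}\quad|\nabla D_k|\le4|\partial_{\nu_k}D_k|\ \text{ if }\tau=1 .
\end{equation}
So the lemma applies again, and all these estimates hold for every $k$.

\smallskip\noindent\textbf{Step 2 (The graph).}
Apply Theorem \ref{height} with $\eta=\theta/100$ in the balls $B_{r_k}(y)$. For small $\varepsilon_0$ and all $t\le1/8$ we obtain two properties. The set $K\cap B_t(y)$ lies within distance $t/10$ of the horizontal plane through $y$. Conversely, each point of that plane in $B_t(y)$ lies within distance $t/10$ of $K$.

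By the first property, $K\cap B_{1/16}$ is contained in the graph of a $1/9$-Lipschitz function $f$. Suppose that some $z\in B'_{1/64}$ has distance $t>0$ from $\pi(K\cap\overline B_{1/16})$, and let $y$ realize this distance. Then $t\le|z|$. The second property, used in $B_{2t}(y)$, gives a point of $K$ within distance $t/5$ of $(z,y_n)$. This contradicts the choice of $y$. Hence $K\cap Z_{1/64}$ is the whole graph of $f$ over $B'_{1/64}$.

Let $q_k$ be the slope of the plane $\nu_k^\perp$. For $y$ on the graph, \eqref{decay} gives
$$\int_{B'_{r_k/2}(y')\cap B'_{1/64}}|\nabla f-q_k|^2\le Cr_k^{d+2s}.$$
By Campanato's criterion, $f\in C^{1,s}$.

The argument so far works for any $s<1/2$, and with the factor $4$ in place of $2$ in the assumption, provided that $\varepsilon_0$ is decreased. By \eqref{decay} and \eqref{grow}, these stronger assumptions hold in $B_{r_k}(y)$ for large $k$. So $f$ is locally $C^{1,s}$ for every $s<1/2$.

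\smallskip\noindent\textbf{Step 3 (The type).}
Let $y$ lie on the graph. By the third estimate of Lemma \ref{improve}, $\ell_k^\pm$ converges to an affine function $\ell_\infty^\pm$. By Poincar\'e's inequality on the two sides of the graph, $\ell_\infty^\pm(y)$ and $\nabla\ell_\infty^\pm$ are the one-sided approximate limits of $u$ and $\nabla u$ at $y$.

If $\tau=0$, then $|D_k(y)|\ge1/(2\varepsilon_0)$ for all $k$, so $y\in\Gamma_0$. In the constrained case, Theorem \ref{height}(ii) gives $|D_k(y)|\le r_k|\nabla D_k|\to0$, while $|\nabla D_k|\ge1/(2\varepsilon_0)$. So $y\in\Gamma_1$.
\end{proof}

\begin{corollary}\label{regular}
Let $n\ge2$, $\beta\le\alpha<2\beta$, $\kappa\ge0$ and $g\in L^\infty(\Omega)$, and let $u$ be a minimizer. There is a relatively closed set $\Sigma\subset K$ with $\HH^{n-1}(\Sigma)=0$ such that $K\setminus\Sigma$ is a hypersurface of class $C^{1,s}$ for every $s<1/2$. If $\alpha>\beta$, each component of $K\setminus\Sigma$ is contained in $S_u$ or in $S_{\nabla u}\setminus S_u$.
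\end{corollary}
\begin{proof}
Call a point of $K$ regular if, in some neighborhood of it, $K$ is such a hypersurface and, when $\alpha>\beta$, is contained in $\Gamma_0$ or in $\Gamma_1$. The regular points form a relatively open set, and we let $\Sigma$ be its complement in $K$. By Theorem \ref{density}, it suffices to verify the assumptions of Theorem \ref{main} at $\HH$-almost every $x\in\Gamma_\tau$, for small $r$ and after a rotation.

At almost every such point, $K$ has an approximate tangent plane $\nu^\perp$, and $\nu_K\otimes\nu_K$ has a Lebesgue point. Moreover the measures $b(u)\,dx$ and $\HH\rest\Gamma_{1-\tau}$ have $d$-dimensional density zero there. Hence $\ex(x,r,\nu)\to0$ as $r\to0$. By the lower density bound the approximate tangent plane is a true tangent plane, so Definition \ref{flat}(2) holds for small $r$.

We may also assume that the one-sided limits $u^\pm(x)$ and $\nabla u^\pm(x)$ exist and are finite. On $B_{r/8}(x\pm r\nu/4)$, the mean squares of $u-\ell^\pm$ and $\nabla(u-\ell^\pm)$ are $O(r^3)$ and $O(r)$, by Poincar\'e's inequality. Therefore
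$$\sup_{B_r(x)}|D-(u^+(x)-u^-(x))|\to0,\qquad\nabla D\to\nabla u^+(x)-\nabla u^-(x).$$
If $\tau=0$, this gives $J_0(x,r,\nu)\to\infty$. If $\tau=1$, then $S_u$ has density zero at $x$, and Theorem \ref{height}(ii) gives $|\nabla D|\le2|\partial_\nu D|$ for small $r$. Since $\nabla D$ has a nonzero limit, $J_1(x,r,\nu)\to\infty$.
\end{proof}

\end{document}
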